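\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\OGC}{\mathrm{OGC}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ant}{\mathsf{S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Lie bialgebras to Hopf algebras via spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula of Kontsevich type for the universal quantization of Lie bialgebras. The product and the coproduct are sums over trivalent graphs, weighted by Gaussian integrals. No graph has a directed cycle, so the formula is functorial and holds in any dimension, whereas the integral formula of Merkulov and Willwacher needs traces. Each weight is built from two sums over spanning forests, one rooted at the sources and one at the targets, resembling the forest map of Andersson and \v Zivkovi\'c. Where vertices collide the two sums become equal, and this removes all corrections to the Lie bialgebra axioms. The formula is self-dual, and its antipode has a closed form.
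\end{abstract}

\maketitle

\section{Introduction}

This paper starts from the explicit quantization of Lie bialgebras found by S.\ Merkulov and T.\ Willwacher in \cite{MW}. It has two steps,
$$
\{\text{Lie bialgebras}\}\longrightarrow\{\text{quantizable Lie bialgebras}\}\longrightarrow\{\text{bialgebras}\}.
$$
Like Kontsevich's star product \cite{K}, each step is a sum over graphs whose coefficients are configuration space integrals. The second step uses only oriented graphs, that is, graphs without directed cycles. It cannot be applied directly to a Lie bialgebra, because collisions of several vertices add an infinite series of terms to the axioms. These terms form a Maurer--Cartan element of the oriented graph complex $\OGC_3$. The first step compensates for them, but it uses directed cycles, which are evaluated as traces. The composite is therefore defined only in finite dimension. It is not a universal quantization in the sense of \cite{Dr,EK2}, meaning one that is written with the bracket and the cobracket alone and is natural in all morphisms.

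This leaves the problem of finding an integral formula without directed cycles. For Poisson structures there is none \cite{Dito,Wi}. For Lie bialgebras the corresponding obstruction group is $H^1(\OGC_3)\cong H^1(\GC_2)$, see \cite{Wi}, and to our knowledge its vanishing is still a conjecture. We solve the problem without computing this group.

The graphs we use are oriented and trivalent, with $p$ inputs and $q$ outputs. A $(p,q)$-graph $\Gamma$ describes a composition of brackets and cobrackets, with value $\Gamma(\xi_1,\dots,\xi_p)\in\Sym(\g)^{\otimes q}[\hbar]$. Its weight $w(\Gamma)$ is the expected signed number of ways to draw it in a half-space so that its edges have prescribed, independent, standard normal slopes. The definitions are in Subsections \ref{ss:graphs} and \ref{ss:slopes}.

\begin{thm}\label{thm:main}
The integrals $w(\Gamma)$ converge absolutely. For every real Lie bialgebra $\g$, of any dimension, the formulas
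\begin{align}
e^{\xi}\star e^{\eta}&=\exp\Big(\xi+\eta+\sum_{\text{prime $(2,1)$-graphs}}\frac{w(\Gamma)}{|\Aut\Gamma|}\,\Gamma(\xi,\eta)\Big),\label{eq:product}\\
\Delta(e^{\xi})&=\exp\Big(\xi\otimes1+1\otimes\xi+\sum_{\text{prime $(1,2)$-graphs}}\frac{w(\Gamma)}{|\Aut\Gamma|}\,\Gamma(\xi)\Big)\label{eq:coproduct}
\end{align}
make $\Sym(\g)[[\hbar]]$, with its usual unit and counit, a Hopf algebra that quantizes $\g$. This quantization is universal.
\end{thm}

The exponentials are taken with respect to the commutative product. The symmetries of the integrals give the following corollary.

\begin{cor}\label{cor:main}
The coproduct is obtained from the product by reversing all edges, and the product is even in $\hbar$. The antipode is
$$
\ant=\Sym\big(-e^{-\hbar D/4}\big),\qquad D=[\ ,\ ]\circ\delta:\g\to\g .
$$
\end{cor}

Our weights resemble the map in the following result of A.\ Andersson and M.\ \v Zivkovi\'c.

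\begin{thm}[\cite{AZ}]
Send a hairy graph to the sum over its spanning forests rooted at the hairs, with the forest edges directed away from the roots and each other edge replaced by a bivalent target. This is a quasi-isomorphism from the hairy graph complex in dimension $n$ to the oriented graph complex in dimension $n+1$, with the differential that preserves the number of sources.
\end{thm}

An analogue of this construction appears in our integrals. An oriented graph carries a height function, and its sources are kept fixed. Integrating out one further coordinate then gives a sum over the spanning forests rooted at the sources (Proposition \ref{prop:forest}). A second coordinate gives the same sum for the targets. The behaviour of these sums at the boundary is read off from a single forest grown edge by edge, as the homology is in \cite{AZ} (Lemma \ref{lem:ext}). At a collision of vertices the two sums coincide, and for Gaussian slopes their product is zero as soon as the colliding subgraph has a cycle (Lemma \ref{lem:square}).

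\begin{rem}
The existence of a universal quantization is the theorem of P.\ Etingof and D.\ Kazhdan \cite{EK1,EK2}. Other constructions are in \cite{E2,Ta,Se}, and a classification is in \cite{MW2}. They take a Drinfeld associator or a formality morphism as input. What is new here is the formula, whose proof uses neither. Our weights are real numbers. We do not determine the associator to which they correspond, and we do not treat strongly homotopy Lie bialgebras.
\end{rem}

\begin{rem}
Integral formulas for bialgebras were first proposed by B.\ Shoikhet \cite{Sh}, on spaces suggested by Kontsevich. The geometry of Subsection \ref{ss:slopes}, with two half-planes whose heights are inverse to each other, is that of \cite{MW}, where the slopes have compactly supported distributions. Lemma \ref{lem:square} is, in other variables, the non-renormalization theorem of P.-H.\ Balduf and D.\ Gaiotto \cite{BG}, which arose from \cite{GKW}. Its relation to Pfaffians is explained in \cite{BH,BHP}. We include a short proof, using the trace argument of \cite{Ro}.
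\end{rem}

\subsection*{Structure of the paper}
Section \ref{s:def} sets up the graphs and the operators they define. Section \ref{s:w} introduces the weights and studies them through spanning forests. Theorem \ref{thm:main} is proved in Section \ref{s:proof}, and Corollary \ref{cor:main} in Section \ref{s:ant}.

\section{Required definitions and known results}\label{s:def}

\subsection{General notation}
Vector spaces are real, and tensor products over $\R[[\hbar]]$ are completed. A \emph{Lie bialgebra} has a Lie bracket and a Lie cobracket $\delta(\xi)=\xi'\otimes\xi''\in\Lambda^2\g\subset\g\otimes\g$ such that
\begin{equation}\label{eq:cocycle}
\delta[\xi_1,\xi_2]=\sum_{\sigma,\rho\in\mathbb S_2}\sgn(\sigma)\sgn(\rho)\,\rho\big(\xi_{\sigma1}'\otimes[\xi_{\sigma1}'',\xi_{\sigma2}]\big).
\end{equation}
A \emph{quantization} of $\g$ is a topologically free Hopf algebra $H$ over $\R[[\hbar]]$ with $H/\hbar H\cong U(\g)$, such that $(\Delta-\Delta^{op})/\hbar$ induces $\delta$ on $\g$.

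Exponentials are generating functions: for $\xi=\sum t_j\eta_j$, the coefficient of $t_1\cdots t_n$ in $e^\xi$ is $\eta_1\cdots\eta_n\in\Sym(\g)$.

\subsection{Graphs with fixed sources and targets}\label{ss:graphs}
A \emph{$(p,q)$-graph} is a finite directed graph without directed cycles, with $p$ numbered \emph{inputs}, $q$ numbered \emph{outputs} and $k\ge0$ \emph{internal vertices}. We require the following.
\begin{itemize}
\item No edge ends at an input, starts at an output, or joins an input to an output.
\item An internal vertex is either a \emph{bracket}, with two incoming edges and one outgoing edge, or a \emph{cobracket}, with one incoming edge and two outgoing edges.
\end{itemize}
Multiple edges are allowed. Inputs and outputs are called \emph{boundary vertices}; they may have any valence, including zero, and automorphisms fix them. We write $n_\mu$ and $n_\delta$ for the numbers of brackets and cobrackets. At each internal vertex we order the two edges that have the same direction.

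A graph is \emph{prime} if its internal vertices span a non-empty connected subgraph. It is \emph{full} if it is prime and no boundary vertex is isolated. Every graph is the union of its prime components, glued along the boundary vertices.

Let $\cG(p,q)$ be the space of formal series of $(p,q)$-graphs, modulo two kinds of relations. Changing the order at a vertex changes the sign. For every graph without directed cycles that has one four-valent internal vertex, with edges in both directions, we impose on its resolutions the Jacobi identity, the co-Jacobi identity or \eqref{eq:cocycle}. Gluing along the boundary vertices makes $\cG(p,q)$ a commutative algebra.

Let $W$ be a function on $(p,q)$-graphs that changes sign with the orders. Put
$$
[W]=\sum_\Gamma\frac{W(\Gamma)}{|\Aut\Gamma|}\,\Gamma\in\cG(p,q),
$$
summing over isomorphism classes. Equivalently, one sums over graphs with numbered internal vertices and chosen orders, with the factor $1/(2^kk!)$. We call $W$ \emph{multiplicative} if $W(\Gamma)$ is the product of its values on the prime components. In that case $[W]$ is the exponential of its prime part.

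\subsection{Operators}
Place $\xi_i\in\g$ on every edge that leaves input $i$. Apply $[\ ,\ ]$ at the brackets and $\hbar\delta$ at the cobrackets. Multiply the elements that arrive at output $j$ in the $j$-th factor of $\Sym(\g)^{\otimes q}$. The result is the \emph{value} $\Gamma(\xi_1,\dots,\xi_p)$. Define
$$
\Op(W)\big(e^{\xi_1}\otimes\dots\otimes e^{\xi_p}\big)=\big(e^{\xi_1+\dots+\xi_p}\big)^{\otimes q}\sum_\Gamma\frac{W(\Gamma)}{|\Aut\Gamma|}\,\Gamma(\xi_1,\dots,\xi_p).
$$
A graph with $d$ edges at the inputs has $d+n_\delta-n_\mu$ edges at the outputs. Hence only finitely many graphs contribute to a given power of $\hbar$ on given polynomials. So $\Op(W)$ is a well defined map $\Sym(\g)^{\otimes p}[[\hbar]]\to\Sym(\g)^{\otimes q}[[\hbar]]$, and it depends only on $[W]$.

\subsection{Cuts}
A set $A$ of internal vertices is \emph{lower} if every edge that ends in $A$ starts in $A$ or at an input. We always denote the set of the other internal vertices by $B$. Either set may be empty. We define two kinds of cuts, and their \emph{pieces}.

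Let $\Gamma$ be a $(3,1)$-graph.
\begin{itemize}
\item A \emph{$0$-cut} is a lower set $A$ that receives no edge from input $3$. Its pieces are two $(2,1)$-graphs. The graph $\Gamma_A$ has inputs $1,2$, and all edges leaving $A$ go to its output. In $\Gamma_B$, the edges coming from $A$ or from inputs $1,2$ start at the first input, and those from input $3$ start at the second.
\item A \emph{$1$-cut} is a lower set $A$ that receives no edge from input $1$. Now $\Gamma_A$ has inputs $2,3$. In $\Gamma_B$, the edges coming from input $1$ start at the first input, and the other entering edges start at the second.
\end{itemize}
Let $\Gamma$ be a $(2,2)$-graph.
\begin{itemize}
\item A \emph{$0$-cut} is any lower set $A$. Its pieces are the $(2,1)$-graph $\Gamma_A$ and the $(1,2)$-graph $\Gamma_B$.
\item A \emph{$1$-cut} is a lower set with decompositions $A=A_1\sqcup A_2$ and $B=B_1\sqcup B_2$ of the following kind. Every edge ending in $A_i$ starts in $A_i$ or at input $i$, and every edge starting in $B_j$ ends in $B_j$ or at output $j$. The pieces are the $(1,2)$-graphs $\Gamma_{A_i}$ and the $(2,1)$-graphs $\Gamma_{B_j}$. An edge from $A_i$ to $B_j$ or to output $j$ ends at output $j$ of $\Gamma_{A_i}$. An edge from $A_i$ or from input $i$ to $B_j$ starts at input $i$ of $\Gamma_{B_j}$.
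\end{itemize}
Given a multiplicative function $w$ on $(2,1)$- and $(1,2)$-graphs, put
$$
W^s(\Gamma)=\sum_{s\text{-cuts of }\Gamma}\ \prod_{\text{pieces }\Gamma'}w(\Gamma'),\qquad s=0,1 .
$$
Cuts are chosen independently on the prime components, so $W^s$ is multiplicative.

\begin{lemma}\label{lem:comp}
Let $m$ and $\Delta$ be the operators $\Op(w)$ of types $(2,1)$ and $(1,2)$. In type $(3,1)$ we have
$$
m(m\otimes\id)=\Op(W^0),\qquad m(\id\otimes m)=\Op(W^1),
$$
and in type $(2,2)$ we have
$$
\Delta m=\Op(W^0),\qquad (m\otimes m)(23)(\Delta\otimes\Delta)=\Op(W^1).
$$
\end{lemma}
\begin{proof}
The operators applied first produce, in each tensor factor, terms $e^\xi v_1\cdots v_n$, where the $v_j$ sit on output edges. The next operators act on them by the Leibniz rule. Each of their input edges receives either $\xi$ or one of the $v_j$, no $v_j$ is used twice, and each unused $v_j$ is sent to an output. These choices are exactly the ways of gluing the pieces to a graph with a cut. For numbered graphs, the factors $1/(2^kk!)$ match after counting the ways to distribute the numbers among the pieces.
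\end{proof}

\subsection{The associahedron}
Let $P=\{0=h_0<h_1<\dots<h_k\}/\R_{>0}$. Its Fulton--MacPherson compactification $\bar P$ is the associahedron \cite{AS,Si}. We use these standard facts.

The space $\bar P$ is a compact manifold with corners. Its faces of codimension one correspond to the intervals $I\subset\{0,\dots,k\}$ with $2\le|I|\le k$. A point of the open face $I$ consists of a configuration in which the $h_i$, $i\in I$, coincide, and of their relative positions up to affine maps. Faces that meet correspond to intervals that are nested or disjoint. Suppose a point lies on exactly the faces $I\in\mathcal I$, with defining functions $t_I$. Near this point, with $h_k=1$, we have
\begin{equation}\label{eq:monomial}
h_j-h_i=(\text{positive smooth function})\cdot\prod_{I\in\mathcal I,\ i,j\in I}t_I,\qquad i<j .
\end{equation}

\section{The weight $w$}\label{s:w}

\subsection{Slopes}\label{ss:slopes}
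Let $\Gamma$ be a $(p,q)$-graph. Give input $i$ the coordinates $x=X_i$, $h=0$, and output $j$ the coordinates $y=Y_j$, $h=\infty$, where
$$
X_1<\dots<X_p,\qquad Y_1<\dots<Y_q .
$$
Give each internal vertex $v$ a position $(x_v,y_v,h_v)\in\R^2\times\R_{>0}$, so that $h$ increases strictly along every edge.

Let $G^x$ be $\Gamma$ without its outputs and their edges, and let $G^y$ be $\Gamma$ without its inputs and their edges. An edge $e$ from $v$ to $v'$ has \emph{lengths} and \emph{slopes}
$$
\ell_e=h_{v'}-h_v,\quad a_e=\frac{x_{v'}-x_v}{\ell_e}\quad(e\in G^x),\qquad\quad
\ell'_e=\frac1{h_v}-\frac1{h_{v'}},\quad b_e=\frac{y_{v'}-y_v}{\ell'_e}\quad(e\in G^y).
$$
Put $g(t)=(2\pi)^{-1/2}e^{-t^2/2}$ and $\gamma(t)=g(t)\,dt$. To an internal vertex $v$ we attach the $3$-form
\begin{equation}\label{eq:vertex}
\omega_v=\begin{cases}
\phantom{-}\gamma(a_{e_1})\,\gamma(a_{e_2})\,\gamma(b_{e})&\text{for a bracket with incoming $e_1,e_2$ and outgoing $e$,}\\
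-\gamma(a_{e})\,\gamma(b_{e_1})\,\gamma(b_{e_2})&\text{for a cobracket with incoming $e$ and outgoing $e_1,e_2$.}
\end{cases}
\end{equation}
Every slope occurs exactly once in the closed $3k$-form $\Omega_\Gamma=\bigwedge_v\omega_v$.

The slopes are invariant under the group of maps $(x,y,h)\mapsto(tx+\alpha,\,y/t+\beta,\,th)$, $t>0$. Let $M(\Gamma)$ be the space of all positions modulo this group. We normalize the boundary vertices as follows:
$$
\begin{array}{c|cccc}
(p,q)&(2,1)&(1,2)&(3,1)&(2,2)\\\hline
X&(0,1)&0&(0,u,1)&(0,1)\\
Y&0&(0,1)&0&(0,u)
\end{array}
$$
Here $0<u<1$ in type $(3,1)$, and $0<u<\infty$ in type $(2,2)$. We orient $M(\Gamma)$ by $\bigwedge_v dx_v\,dy_v\,dh_v$, preceded by $du$ if $p+q=4$. For $p+q=3$ the \emph{weight} is
\begin{equation}\label{eq:weight}
w(\Gamma)=\int_{M(\Gamma)}\Omega_\Gamma ,
\end{equation}
with $w(\Gamma)=1$ if $k=0$. The same order of the vertices is used in the form and in the orientation, so this order does not matter.

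\subsection{Forests}
A \emph{source forest} is a subgraph of $G^x$ that contains all its vertices, has no cycles, and has exactly one input in each component. \emph{Target forests} in $G^y$ are defined in the same way with the outputs.

\begin{prop}\label{prop:forest}
Let $p+q=3$. The integral of $\bigwedge_{e\in G^x}\gamma(a_e)$ over the coordinates $x_v$ is the following form in the heights:
$$
\Phi^x_\Gamma=\sum_{\text{source forests }\tau}\pm\prod_{e\in\tau}\ell_e^{-1}\Big(\int_{\R^k}\prod_{e\notin\tau}a_e\prod_{e\in G^x}g(a_e)\,dx\Big)\bigwedge_{e\notin\tau}d\log\ell_e .
$$
The integral over the $y_v$ gives the analogous sum $\Phi^y_\Gamma$ over target forests, and $w(\Gamma)=\pm\int\Phi^x_\Gamma\wedge\Phi^y_\Gamma$.
\end{prop}
\begin{proof}
We have $da_e=\ell_e^{-1}d(x_{v'}-x_v)-a_e\,d\log\ell_e$. A term that contains all the $dx_v$ takes the first summand on a set $\tau$ of $k$ edges. Its coefficient is a minor of the incidence matrix, which is $\pm1$ if $\tau$ is a source forest and $0$ otherwise. The last claim is Fubini's theorem, which is justified in Proposition \ref{prop:conv}.
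\end{proof}

The edges outside $\tau$ carry $1$-forms. They play the part of the bivalent targets in the map of \cite{AZ}.

For any graph $G$ with directed edges and positive lengths $\ell$, let $L(G)\subset\R^{E(G)}$ be the space of slope vectors $((x_{v'}-x_v)/\ell_e)_e$ of all functions $x$ on the vertices. A slope vector determines $x$ up to a translation of each component. The slopes on a maximal forest are linear coordinates on $L(G)$, and $L(G)$ does not change when all lengths are multiplied by the same number.

\subsection{The square of a sum over forests}

\begin{lemma}\label{lem:square}
Let $G$ have a cycle, not necessarily directed. Consider the bundle with fibre $L(G)\oplus L(G)\ni(a,b)$ over the space of all lengths. The integral of $\bigwedge_e\gamma(a_e)\gamma(b_e)$ along its fibres is zero.
\end{lemma}
\begin{proof}
Put $z=a+ib$. The integrand is a constant times $e^{-|z|^2/2}\bigwedge_e dz_e\,d\bar z_e$, which is invariant under orthogonal changes of basis. Let $\Theta$ be the diagonal matrix with entries $d\log\ell_e$. The vector $(\ell_ez_e)_e$ lies in a subspace that does not depend on $\ell$. Therefore $dz+\Theta z$ takes values in $L(G)\otimes\mathbb C$.

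Fix a point of the base. Let the $r\ge1$ rows of a matrix $Q$ be an orthonormal basis of $L(G)^\perp$, and let $\Pi=1-Q^TQ$ be the projection to $L(G)$. Then $Q\,dz=-Q\Theta z$ has no component along the fibre. So the fibre integral is a constant times the expectation of
$$
\bigwedge_{j=1}^r(Q\Theta z)_j\wedge(Q\Theta\bar z)_j
$$
for a standard complex Gaussian vector $z$ in $L(G)\otimes\mathbb C$. The factors are $1$-forms, so Wick's formula gives a constant times $\det(Q\Theta\Pi\Theta Q^T)$.

Since $\Theta^2=0$, we have $Q\Theta\Pi\Theta Q^T=-N^2$, where $N=Q\Theta Q^T$ is a matrix of $1$-forms. Moving the first factor to the end shows that $\tr N^{2j}=-\tr N^{2j}$, so $\tr N^{2j}=0$ for all $j\geq1$. The entries of $N^2$ commute, and Newton's identities give $\det N^2=0$.
\end{proof}

\subsection{Extending to the boundary}
Let $\Gamma$ be full, so that $G^x$ and $G^y$ are connected. A \emph{chamber} is a numbering of the internal vertices that increases along the edges. The heights that are ordered in this way form a copy of $P$. Put $L^x=L(G^x)$ with the lengths $\ell$, and $L^y=L(G^y)$ with the lengths $\ell'$. The part of $M(\Gamma)$ over the chamber is the subset of the bundle $L^x\oplus L^y\to P$ given by the linear inequalities $X_{i+1}>X_i$ and $Y_{j+1}>Y_j$. These parts cover $M(\Gamma)$ up to a null set.

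To a face $I$ of $\bar P$ we assign sets of vertices $I^x\subset G^x$ and $I^y\subset G^y$. If $0\notin I$, both are equal to $I$. If $I=\{0\}\cup A$, then $I^x$ consists of $A$ and all inputs, and $I^y$ consists of $B$ and all outputs. We write $G[U]$ for the subgraph induced on $U$, and $G/U$ for the result of contracting all edges of $G[U]$.

\begin{lemma}\label{lem:ext}
The bundle $L^x$ extends to a smooth subbundle of $\bar P\times\R^{E(G^x)}$. Each inequality $X_{i+1}>X_i$ extends as $\lambda>0$, where $\lambda$ is a smooth, nowhere vanishing section of the dual bundle. Over the open face $I$,
$$
L^x=L\big(G^x[I^x]\big)\oplus L\big(G^x/I^x\big),
$$
where each summand carries the limit of its own lengths, taken up to a common factor. There $\lambda$ is a positive multiple of $X_{i+1}-X_i$. This difference is computed in the first summand if the two inputs are connected in $G^x[I^x]$, and in the second summand otherwise. The same holds for $L^y$ and the outputs.
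\end{lemma}
\begin{proof}
We work near a point that lies on exactly the faces $I\in\mathcal I$. By \eqref{eq:monomial}, up to positive smooth factors,
$$
\ell_e=\prod_{I:\,e\subset I^x}t_I,\qquad\quad
\ell'_e=\prod_{I\ni0}t_I^{-1}\cdot\prod_{I:\,e\subset I^y}t_I .
$$
For the second formula, use that $\ell'_e$ equals $(h_{v'}-h_v)/(h_vh_{v'})$, or $1/h_v$ if $v'$ is an output. Its first factor does not depend on $e$ and can be dropped. The sets $I^x$ are pairwise nested or disjoint, and so are the sets $I^y$. The two cases are thus alike, and we treat $L^x$.

Grow a forest edge by edge, starting inside the smallest sets $I^x$ and making it maximal in each set before passing to a larger one. We end with a spanning tree $\tau$ of $G^x$ that restricts to a maximal forest in every $G^x[I^x]$. In the coordinates $a_f$, $f\in\tau$, the space $L^x$ is given by
\begin{equation}\label{eq:path}
a_e=\sum_f\pm\frac{\ell_f}{\ell_e}\,a_f ,
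\end{equation}
where $f$ runs over the path in $\tau$ between the ends of $e$. If $e\subset I^x$, this path lies in $I^x$. So all the ratios $\ell_f/\ell_e$ are smooth, and $L^x$ extends.

The sets $I^x$ that contain an input contain all inputs, and they form a chain. Add to this chain the set of inputs and the set of all vertices. Let $U$ be its smallest member in which inputs $i$ and $i+1$ are connected, and let $U'$ be the preceding member. The path in $\tau$ between the two inputs lies in $U$, and it has an edge $f_0$ with exactly one end in $U'$. A set $I^x$ contains $f_0$ if and only if it contains $U$. Hence
\begin{equation}\label{eq:lambda}
\frac{X_{i+1}-X_i}{\ell_{f_0}}=\sum_f\pm\frac{\ell_f}{\ell_{f_0}}\,a_f
\end{equation}
has smooth coefficients, one of which is $\pm1$. Dividing by its norm gives a global section $\lambda$. The description over a face follows by setting $t_I=0$ in \eqref{eq:path} and \eqref{eq:lambda}.
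\end{proof}

\subsection{The final formula}

\begin{prop}\label{prop:conv}
The integral \eqref{eq:weight} converges absolutely, and $w$ is multiplicative. If some prime component of $\Gamma$ is not full, then $\Omega_\Gamma=0$.
\end{prop}
\begin{proof}
The space and the form are products over the prime components, so let $\Gamma$ be prime. If it is not full, it meets only one input $i$ and one output $j$. Then the flow
$$
(x-X_i,\ y-Y_j,\ h)\mapsto\big(t(x-X_i),\ (y-Y_j)/t,\ th\big)
$$
preserves all slopes and moves every point, so the top degree form $\Omega_\Gamma$ vanishes. If $\Gamma$ is full, Lemma \ref{lem:ext} extends $\Omega_\Gamma$, for each chamber, to a smooth form on a vector bundle over the compact space $\bar P$. It has Gaussian decay along the fibres.
\end{proof}

The operators $m=\star$ and $\Delta$ of Theorem \ref{thm:main} are therefore the operators $\Op(w)$.

For a single bracket with its edges coming from inputs $1,2$ in this order, the slopes are $x/h$, $(x-1)/h$ and $-yh$. They give an orientation preserving diffeomorphism onto the half-space $\{a_{e_1}>a_{e_2}\}$, so the weight is $\frac12$. For a single cobracket the slopes are $x/h$, $-yh$ and $(1-y)h$. They give a diffeomorphism onto $\{b_{e_1}<b_{e_2}\}$ that reverses the orientation. With the sign in \eqref{eq:vertex}, the weight is again $\frac12$.

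\subsection{The dual graph}
Let $\Gamma^\vee$ be $\Gamma$ with all edges reversed. For a $(2,1)$-graph, let $\Gamma^{op}$ be $\Gamma$ with its inputs exchanged.

\begin{lemma}\label{lem:sym}
For a $(2,1)$-graph $\Gamma$ we have
$$
w(\Gamma^\vee)=w(\Gamma),\qquad w(\Gamma^{op})=(-1)^{n_\mu}w(\Gamma),\qquad w(\Gamma)=(-1)^{n_\delta}w(\Gamma).
$$
\end{lemma}
\begin{proof}
The map $(x,y,h)\mapsto(y,x,1/h)$ takes $M(\Gamma)$ to $M(\Gamma^\vee)$ and preserves the orientation. It exchanges $a_e$ with $-b_e$, so it exchanges the two forms in \eqref{eq:vertex}. This proves the first identity. The reflections $x\mapsto1-x$ and $y\mapsto-y$ both multiply the orientation by $(-1)^{n_\mu+n_\delta}$. They change the signs of $2n_\mu+n_\delta$ and of $n_\mu+2n_\delta$ slopes, respectively. This proves the other two.
\end{proof}

\section{The formula is a quantization}\label{s:proof}

\begin{thm}\label{thm:stokes}
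We have $[W^0]=[W^1]$ in $\cG(3,1)$ and in $\cG(2,2)$.
\end{thm}
\begin{proof}
Both functions are multiplicative, so it is enough to compare the prime parts.

First let $\Gamma$ be prime but not full. By Proposition \ref{prop:conv}, a piece with internal vertices and an isolated boundary vertex has weight zero. In type $(3,1)$, suppose that input $3$ is isolated. Then only the $0$-cut with $B=\emptyset$ and the $1$-cut with $A=\emptyset$ can contribute. The case of input $1$ is symmetric. If input $2$ is isolated, only the two cuts with $A=\emptyset$ can contribute. In type $(2,2)$, suppose that input $2$ is isolated. Then only the $0$-cut with $A=\emptyset$ and the $1$-cut with $A_2=B=\emptyset$ can contribute. The other boundary vertices are treated in the same way. In every case $W^0(\Gamma)$ and $W^1(\Gamma)$ are both the weight of $\Gamma$ with the isolated vertex erased.

Now let $\Gamma$ be full. Since $p+q=4$, there are exactly two inequalities between boundary vertices. For each chamber, Lemma \ref{lem:ext} writes them as $\lambda_1>0$ and $\lambda_2>0$ on the bundle $L^x\oplus L^y\to\bar P$. Call the sets $\{\lambda_1=0<\lambda_2\}$ and $\{\lambda_2=0<\lambda_1\}$ the \emph{walls}. Call the part of $\{\lambda_1,\lambda_2>0\}$ over the open face $I$ the \emph{stratum} $I$. We give all of them the boundary orientation.

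\begin{lemma}\label{lem:stokes}
The integrals of $\Omega_\Gamma$ over the walls and the strata add up to zero.
\end{lemma}
\begin{proof}
The set $\{\lambda_1\ge0\}$ is a manifold with corners, and $\Omega_\Gamma$ is closed and has Gaussian decay. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Apply Stokes' theorem to $\chi(\lambda_2/\varepsilon)\,\Omega_\Gamma$ and let $\varepsilon\to0$. By dominated convergence, the boundary terms tend to the integrals over the strata and the first wall. The remaining term is an average over $0<t<\varepsilon$ of the integrals over $\{\lambda_2=t,\ \lambda_1\ge0\}$. Over $P$ the functionals $\lambda_1,\lambda_2$ are independent. So, again by dominated convergence, these integrals tend to the integral over the second wall.
\end{proof}

\begin{lemma}\label{lem:cuts}
Summed over all chambers, the walls and the strata with $0\in I$ contribute $W^1(\Gamma)-W^0(\Gamma)$.
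\end{lemma}
\begin{proof}
Let $I=\{0\}\cup A$. Then $A$ is a lower set, and $A$ and $B$ are not empty. Let $p'$ and $q'$ be the numbers of components of $G^x[I^x]$ and $G^y[I^y]$. No internal vertex is a source or a target. Hence every component of the first graph contains an input, and every component of the second contains an output.

Take the union of the strata with a given $A$ over all chambers. By Lemma \ref{lem:ext} it is, up to a null set, a product $M_A\times M_B$. A point of $M_A$ consists of the following data, up to one common scaling:
\begin{itemize}
\item the heights of the vertices of $A$;
\item the $x$-coordinates of $A$ and of the inputs, up to a translation of each of the $p'$ components;
\item the $y$-coordinates of $A$ and of $q'$ outputs, which are the contracted components of $G^y[I^y]$, up to one translation.
\end{itemize}
These data determine the forms $\omega_v$ for $v\in A$. The space $M_B$ is described dually. We get
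$$
\dim M_A=3|A|+(p-p'+q'-2),\qquad \dim M_B=3|B|-(p-p'+q'-2).
$$
The form $\Omega_\Gamma$ is the product of a $3|A|$-form on $M_A$ and a $3|B|$-form on $M_B$. It therefore vanishes unless $p-p'+q'=2$.

In type $(3,1)$ this means $q'=1$ and $p'=2$. If inputs $1$ and $3$ lie in one component, then $\lambda_2$ is a negative multiple of $\lambda_1$, and the stratum is empty. Otherwise input $3$ or input $1$ is the only input in its component. If that component has internal vertices, the flow from Proposition \ref{prop:conv} acts on them and the integrand vanishes. If it has none, $A$ is a $0$-cut or a $1$-cut, and $M_A\times M_B=M(\Gamma_A)\times M(\Gamma_B)$.

In type $(2,2)$ the condition means $p'=q'$. If $p'=q'=1$, we get $M(\Gamma_A)\times M(\Gamma_B)$ for the $0$-cut $A$. If $p'=q'=2$, the components define a $1$-cut. Use the scaling of $M_A$ to put its two outputs at distance one. This gives $M_A=M(\Gamma_{A_1})\times M(\Gamma_{A_2})$, and dually $M_B=M(\Gamma_{B_1})\times M(\Gamma_{B_2})$.

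On a wall, two boundary vertices coincide. In type $(3,1)$ the walls give the two cuts with $A=\emptyset$. In type $(2,2)$ they give the $0$-cuts with $A=\emptyset$ and with $B=\emptyset$. Since $\Gamma$ is full, no other cut has $A$ or $B$ empty. Suppose a cut has $A,B\neq\emptyset$ and non-zero weight. Then all prime components of its pieces are full, so it is one of the cuts found above.

It remains to find the signs. Substitute for $(x_v,y_v,h_v)$ as follows, leaving the other vertices unchanged:
$$
\begin{array}{llll}
(3,1),\ 0\text{-cut},&u\to0:&(ux',\ y'/u,\ uh')&\text{on }A;\\[2pt]
(3,1),\ 1\text{-cut},&u\to1:&\big(u+(1-u)x',\ y'/(1-u),\ (1-u)h'\big)&\text{on }A;\\[2pt]
(2,2),\ 0\text{-cut},&u\to0:&(x'/u,\ uy',\ h'/u)&\text{on }B;\\[2pt]
(2,2),\ 1\text{-cut},&u\to\infty:&(X_i+x'/u,\ uy',\ h'/u)&\text{on }A_i,\\
&&(x',\ Y_j+y',\ h')&\text{on }B_j.
\end{array}
$$
Each substitution has positive Jacobian. The slopes extend smoothly to the limiting value of $u$, with $1/u$ as the parameter in the last case, and there they become the slopes of the pieces. So these coordinates give a collar of the wall or stratum. Its integral is the product of the weights of the pieces, with the sign $-$ at the lower end of the range of $u$ and the sign $+$ at the upper end.
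\end{proof}

\begin{lemma}\label{lem:bulk}
Let $Z(\Gamma)$ be the contribution of the strata with $0\notin I$, summed over all chambers. Then $\sum_{\Gamma\ \mathrm{full}}Z(\Gamma)\,\Gamma/|\Aut\Gamma|=0$ in $\cG(p,q)$.
\end{lemma}
\begin{proof}
On the face $I$ all vertices of $I$ have the same height $h$, and $\ell'_e/\ell_e\to h^{-2}$ for every edge of $\Gamma[I]$. So the first summands of $L^x$ and $L^y$ in Lemma \ref{lem:ext} are the same space $L(\Gamma[I])$. The functionals $\lambda_1,\lambda_2$ involve only the second summands. Hence the stratum is a product, and $\Omega_\Gamma$ splits accordingly. One factor is the bundle $L(\Gamma[I])\oplus L(\Gamma[I])$ over the $(|I|-2)$-dimensional space of relative heights of $I$, with the form $\bigwedge_{e\subset I}\gamma(a_e)\gamma(b_e)$.

If $\Gamma[I]$ has a cycle, the integral vanishes by Lemma \ref{lem:square}. If $\Gamma[I]$ is a forest, the degree of this form equals the rank of the bundle, so the integral vanishes unless $|I|=2$. If the two vertices are not adjacent, the stratum lies in the interior of $M(\Gamma)$. It is then shared by two chambers and cancels.

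We are left with the contraction of a single edge $e$ from $v$ to $v'$, such that $\Gamma/e$ has no directed cycle. Put $\rho=h_{v'}-h_v$. The orientation $dx_v\,dy_v\,dh_v\,dx_{v'}\,dy_{v'}\,dh_{v'}$ equals $dx_v\,dy_v\,dh_v\,da_e\,db_e\,d\rho$, whatever the types of $v$ and $v'$. The form $\gamma(a_e)\gamma(b_e)$ integrates to $1$, and what remains is an integral over $M(\Gamma/e)$.

So it suffices to compare $\omega_v\omega_{v'}$ for the resolutions of one four-valent vertex. Number its edges from $1$ to $4$, the incoming ones first, and abbreviate $\gamma(a_i),\gamma(b_i)$ to $a_i,b_i$. From \eqref{eq:vertex} we get
$$
\begin{array}{c|c}
\text{resolution}&\omega_v\,\omega_{v'}\\\hline
[[\xi_1,\xi_2],\xi_3]&-a_eb_e\cdot a_1a_2a_3b_4\\
(\delta\otimes\id)\delta(\xi_1)&+a_eb_e\cdot a_1b_2b_3b_4\\
\delta[\xi_1,\xi_2]&+a_eb_e\cdot a_1a_2b_3b_4\\
\xi_1'\otimes[\xi_1'',\xi_2]&-a_eb_e\cdot a_1a_2b_3b_4
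\end{array}
$$
The other resolutions come from permuting the incoming or the outgoing edges, which multiplies the form by the sign of the permutation. All resolutions of $\Gamma/e$ are full graphs without directed cycles. Group the pairs $(\Gamma,e)$ by $\Gamma/e$. The integral over $M(\Gamma/e)$ is then multiplied by the Jacobi identity, the co-Jacobi identity or the relation \eqref{eq:cocycle}. Each of these is zero in $\cG(p,q)$.
\end{proof}

Lemmas \ref{lem:stokes} and \ref{lem:cuts} give $W^1(\Gamma)-W^0(\Gamma)=-Z(\Gamma)$ for every full graph. Lemma \ref{lem:bulk} now finishes the proof of the theorem.
\end{proof}

\begin{cor}[Theorem \ref{thm:main}]
The formulas \eqref{eq:product} and \eqref{eq:coproduct} define a universal quantization of Lie bialgebras.
\end{cor}
\begin{proof}
By Theorem \ref{thm:stokes} and Lemma \ref{lem:comp}, $m$ is associative and $\Delta$ is multiplicative. Reversing all edges preserves the relations in $\cG$, and it preserves the weights by Lemma \ref{lem:sym}. It turns the cuts of $(3,1)$-graphs into the cuts that describe $(\Delta\otimes\id)\Delta$ and $(\id\otimes\Delta)\Delta$. So $\Delta$ is coassociative.

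Every prime graph of non-zero weight meets all boundary vertices. Its value therefore vanishes if some $\xi_i$ is zero, or if the counit is applied to an output. This gives all the axioms that involve the unit or the counit.

Modulo $\hbar$ only graphs without cobrackets remain. A prime one is a tree with a single edge to an output. Hence $\Delta$ reduces to the usual coproduct, and $m$ reduces to the commutative product plus terms of lower degree. For $\xi,\eta\in\g$ we have
$$
\xi\star\eta\equiv\xi\eta+\tfrac12[\xi,\eta]\pmod\hbar .
$$
So we get a map of bialgebras $U(\g)\to(\Sym(\g),m,\Delta)|_{\hbar=0}$. It is an isomorphism on the associated graded spaces, hence an isomorphism.

The only full $(1,2)$-graph with one cobracket and one edge at the input is the single cobracket. Therefore
$$
\Delta(\xi)\equiv\xi\otimes1+1\otimes\xi+\tfrac\hbar2\,\delta(\xi)\pmod{\hbar^2},
$$
which is the required first order term. The identity of $U(\g)$ is invertible for the convolution product, and this persists under deformation. So there is an antipode.

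Finally, all operators and identities above are sums of graphs without directed cycles, taken modulo the Lie bialgebra relations. They hold in the PROP of Lie bialgebras, so the quantization is universal.
\end{proof}

\section{Application to duality and the antipode}\label{s:ant}

For the quantization of Etingof and Kazhdan, compatibility with duality up to isomorphism was proved in \cite{EG}, and the square of the antipode was computed in \cite{EK3}. For our formula, duality holds term by term, and the antipode itself can be computed. The operator $D=[\ ,\ ]\circ\delta$ is a derivation of both the bracket and the cobracket. We need the following converse.

\begin{thm}[\cite{E1}]\label{thm:enriquez}
Every universal derivation of Lie bialgebras is a multiple of $D$. Here a universal derivation is an operation $\g\to\g$ in the PROP of Lie bialgebras that is a derivation of the bracket and of the cobracket.
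\end{thm}

\begin{thm}[Corollary \ref{cor:main}]
Reversing all edges exchanges the product and the coproduct, the product is even in $\hbar$, and $\ant=\Sym(-e^{-\hbar D/4})$.
\end{thm}
\begin{proof}
The first two claims are contained in Lemma \ref{lem:sym}. Put $\sigma=\Sym(-\id)$. Conjugation by $\sigma$ multiplies the operator of a graph by $(-1)^{n_\mu+n_\delta}$. By Lemma \ref{lem:sym}, $\sigma$ therefore reverses both the product and the coproduct. The antipode does the same, and $\Sym(e^{\hbar D/4})$ preserves both, by functoriality. Hence
$$
T=\ant\circ\sigma\circ\Sym(e^{\hbar D/4})
$$
is an automorphism of the bialgebra. We show that $T=\id$.

The antipode can be computed recursively from $m(\ant\otimes\id)\Delta=1\cdot\epsilon$, where $\epsilon$ is the counit. So $T$ is a universal operation, graded by the number of internal vertices, and its degree zero part is $\id$. Suppose that $T\neq\id$, and let $T_n$ be its first non-zero term with $n\ge1$.

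The degree $n$ parts of $Tm=m(T\otimes T)$ and $\Delta T=(T\otimes T)\Delta$ say that $T_n$ is a derivation and a coderivation of the undeformed bialgebra $\Sym(\g)$. It is thus induced by a non-zero operation $t:\g\to\g$. Now take the degree $n+1$ parts of the same equations on elements of $\g$, and antisymmetrize. The terms containing $T_{n+1}$ are symmetric and drop out. What remains says that $t$ is a derivation of the bracket and of the cobracket. By Theorem \ref{thm:enriquez}, $t$ is a non-zero multiple of $D$.

On the other hand, apply $m(\ant\otimes\id)\Delta$ to $\xi\in\g$ and take the part with one bracket and one cobracket. The element $\Delta(\xi)$ has no term of this kind, because such a graph with one edge at the input is not full. So this part of $\ant(\xi)$ is
$$
\tfrac\hbar2\cdot\tfrac12[\xi',\xi'']=\tfrac\hbar4D\xi .
$$
The corresponding part of $T(\xi)$ is then $-\frac\hbar4D\xi+\frac\hbar4D\xi=0$, which is a contradiction.
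\end{proof}

\end{document}
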